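# A two-term Weyl law for embedded contact homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the error term in the Weyl law for ECH spectral invariants is bounded on every closed contact three-manifold. If the closed Reeb orbits have measure zero, the error term converges to $-\frac12$ times the Ruelle invariant. In particular, this proves a conjecture of Hutchings on ECH capacities.

## 1. Introduction

Let $(Y,\lambda)$ be a closed connected contact three-manifold, with contact structure $\xi$, Reeb field $R$, Reeb flow $\phi_t$, and $V=\int_Y\lambda\wedge d\lambda$. Fix $\Gamma\in H_1(Y)$ with $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ torsion, and an absolute $\mathbb Z$-grading $I$ on $ECH(Y,\xi,\Gamma;\mathbb Z/2)$. A *class* is a nonzero homogeneous element of this group. For a class $\sigma$ of degree $k=I(\sigma)>0$, with spectral invariant $c_\sigma(\lambda)$, put
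$$e_\sigma(\lambda)=c_\sigma(\lambda)-\sqrt{kV}.$$

### Previous results

- Cristofaro-Gardiner, Hutchings and Ramos [CHR] proved $e_\sigma=o(k^{1/2})$.
- Sun [Su] proved that the energy $E$ of min-max Seiberg–Witten solutions satisfies $|E^2/(8\pi^2k)-V/2|=O(k^{-1/126})$ past the last reducible parameter. Hence $e_\sigma=O(k^{125/252})$.
- Cristofaro-Gardiner and Savale [CS] proved $e_\sigma=O(k^{2/5})$, a relative error of $k^{-1/10}$. To my knowledge this is the best previous bound for general $(Y,\lambda)$.
- For ECH capacities of smooth compact domains in $\mathbb R^4$, Hutchings [H] obtained $O(k^{1/4})$ and Edtmair [E] obtained $O(1)$. Beiner [B1, B2] obtained bounded errors for capacities of some further four-manifolds.
- Hutchings [H, Conjecture 1.5] conjectured that for a generic star-shaped domain the error converges to $-\frac12$ times the Ruelle invariant. This was known for convex and concave toric domains without edges of rational slope; see [H, §1.3].

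### The Ruelle invariant

Choose a metric and a unitary connection $A$ on $\xi$. Along an orbit segment, count the turns made by a nonzero vector $d\phi_t(X)\in\xi$ relative to $A$-parallel transport. Changing $X$ changes the count by less than $\frac12$. By the subadditive ergodic theorem, the asymptotic number of turns per unit time, $\mathrm{rot}_A$, exists almost everywhere. Define
$$\mathrm{Ru}(\lambda)=\int_Y \mathrm{rot}_A\;\lambda\wedge d\lambda+\frac{i}{2\pi}\int_Y\lambda\wedge F_A .$$

Replacing $A$ by $A-i\beta$ changes the two terms by $\mp\frac1{2\pi}\int\beta\wedge d\lambda$. Two metrics differ by a positive symmetric automorphism, which moves directions by less than a quarter turn. So $\mathrm{Ru}$ is independent of both choices. For a trivial connection this is the definition in [H]. Both $\mathrm{Ru}$ and $e_\sigma$ scale linearly when $\lambda$ is multiplied by a positive constant.

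### New results

**Theorem A.** For every $(Y,\lambda,\Gamma)$ as above, $e_\sigma(\lambda)=O(1)$ as $I(\sigma)\to\infty$.

**Theorem B.** If the union of the closed Reeb orbits has measure zero, for example if $\lambda$ is nondegenerate, then
$$c_\sigma(\lambda)=\sqrt{V\,I(\sigma)}-\tfrac12\mathrm{Ru}(\lambda)+o(1)\qquad\text{as } I(\sigma)\to\infty .$$

For a smooth star-shaped domain $X\subset\mathbb R^4$, the capacity $c_j(X)$ is the spectral invariant of the class of degree $2j$, and $V=2\,\mathrm{vol}(X)$. Nondegeneracy is $C^\infty$-generic, so we obtain Hutchings' conjecture.

**Corollary.** If the closed characteristics of $\partial X$ have measure zero, then $c_j(X)-2\sqrt{j\,\mathrm{vol}(X)}\to-\frac12\mathrm{Ru}(X)$.

For the ball of capacity 1, the error has $\liminf=-\frac32$ and $\limsup=-\frac12$ [H, Example 1.2]. So Theorem A is sharp, and the hypothesis of Theorem B cannot be dropped.

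These theorems are proved with a metric that depends on $k$. We also improve Sun's estimate in his own fixed-metric setting, without claiming sharpness there. His min-max generators are *carriers* in the sense of §3.

**Theorem C.** Fix an adapted metric, a perturbation form $\mu$, and $\epsilon>0$. Every irreducible carrier of a class of large degree $k$, at any value $r\ge2$ of Taubes's parameter, satisfies
$$\Big|\frac{E^2}{8\pi^2k}-\frac V2\Big|\le C_\epsilon\,k^{-1/4+\epsilon}.$$

### Method

The min-max framework and its differential equation come from [T, CHR, Su], and the use of eta invariants from [CS]. We stretch the metric along $\xi$ so that its volume is of order $\sqrt k$ while its geometry stays bounded. An integral estimate for spectral flow then gives Theorem A.

The resulting bound on $e_\sigma+\frac12\mathrm{Ru}$ is small when the linearized flow is nearly isometric on long flow boxes that fill most of $Y$. We arrange this by inserting one quarter turn in each box, an idea from the Mañé–Bochi method [Bo]. As in [E], the region under the graph of such a rotation is filled by balls. This shows that the insertion hardly changes $e_\sigma$.

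## 2. The degree and the Chern–Simons functional

Give $Y$ a metric $g$ and the spin-c structure $\mathfrak s_\xi+\mathrm{PD}(\Gamma)$. Fix a flat connection on its determinant line, inducing $\nabla_0$ on spinors. A real one-form $b$ gives the connection $\nabla=\nabla_0-ib$. Let $\gamma$ be $-i$ times Clifford multiplication, so that $\gamma_1\gamma_2=i\gamma_3$ in an oriented orthonormal frame. Then $D_b=i\sum\gamma_j\nabla_j=D_0+\gamma(b)$, and
$$D_b^2=\nabla^*\nabla+\tfrac14\mathrm{scal}-\gamma(*db).\tag{2.1}$$
Put $cs(b)=\int b\wedge db$. Unmarked norms of sections are $L^2$ norms.

The extended Hessian at a configuration $c=(b,\Psi)$ acts on $(\Omega^1\oplus\Omega^0)\oplus\{\text{spinors}\}$ by
$$\mathcal H_c=\begin{pmatrix}\mathcal S&B^*\\ B&D_b\end{pmatrix},\qquad \mathcal S(\beta,f)=(*d\beta+df,\ d^*\beta),\qquad B(\beta,f)=(\gamma(\beta)+if)\Psi .$$
Its spectral flow defines the Floer grading. Counting zero eigenvalues as positive extends the grading to all configurations. Let $\deg c$ be minus this grading, normalized to match $I$ under Taubes's isomorphism $ECH_*\cong\widehat{HM}^{-*}$.

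The Atiyah–Patodi–Singer formula for the absolute grading ([KM, §28.3], [CS, §2.2 and Appendix]) gives
$$\Big|\deg(b,0)-\frac{cs(b)}{4\pi^2}\Big|\le C\big(|\eta(D_b)|+|\eta(\mathcal S)|+\dim\ker D_b+1\big),\tag{2.2}$$
with $C$ independent of $g$ and $b$.

Below, "bounded geometry" and "bounded derivatives" concern derivatives up to a fixed finite order. Fix an integer $N$ large enough for all the heat kernel estimates used.

For a smooth function $h\ge1$, call $(g,h)$ **$K$-bounded** if $\tilde g=h^2g$ has injectivity radius at least $1/K$, and both its curvature and $d\log h$ have $C^N(\tilde g)$-norm at most $K$. Then $|\mathrm{Rm}_g|\le Ch^2$ and $\int h^3\ge1/C$.

In this section $(g,h)$ is $K$-bounded and $\frac32<p<2$. Constants depend only on $K$, $p$ and the fixed data $(Y,\xi,\Gamma,I)$.

We start with a weak form of the Cwikel–Lieb–Rozenblum bound.

**Lemma 2.1.** Consider a Euclidean bundle of rank at most 8 with any metric connection, and a continuous function $W\ge0$. A space of $H^1$ sections on which $\int(|\nabla v|^2+h^2|v|^2)\le\int W|v|^2$ has dimension at most $C\int W^p$.

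*Proof.* Suppose first that $h=1$, and let $G=(\nabla^*\nabla+1)^{-1}$. By the min-max principle and the Araki–Lieb–Thirring inequality, the dimension is at most
$$\mathrm{Tr}\,(G^{1/2}WG^{1/2})^p\le\mathrm{Tr}\,(G^{p/2}W^pG^{p/2})=\int W^p\,\mathrm{tr}\,G^p(x,x).$$
Kato's inequality bounds the heat kernel by the scalar heat kernel. Since $p>\frac32$,
$$\mathrm{tr}\,G^p(x,x)\le C\int_0^\infty t^{p-1}e^{-t}(1+t^{-3/2})\,dt\le C.$$

In general put $u=h^{-1/2}v$. In the metric $\tilde g$, the hypothesis implies $\int(|\nabla u|^2+|u|^2)\le C\int h^{-2}W|u|^2$. Apply the first case and use $h^{3-2p}\le1$. ∎

**Lemma 2.2.** Let $P$ be a self-adjoint first-order elliptic operator with $n_0$ eigenvalues in $[-1,1]$, and let $Z$ be a symmetric bundle endomorphism. Let $n(t)$ be the largest dimension of a space on which $\|Zv\|\ge t\max(\|Pv\|,\|v\|)$. The spectral flow from $P$ to $P+Z$ has absolute value at most $2n_0+m$, where:

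(a) $m\le3A$, if $n(t)\le At^{-2p}$ for all $t>0$;

(b) $m\le n(\frac12)\log_2(2+2\|Z\|_\infty)$ in all cases.

*Proof.* Form $P'$ by replacing the eigenvalues of $P$ in $[-1,1]$ with $1$. Using $P'$ in place of $P$ changes the spectral flow by at most $2n_0$.

Let $m$ be the number of eigenvalues of modulus at least 1 of the compact operator $ZP'^{-1}$. Then $\sum_{0\le t\le1}\dim\ker(P'+tZ)\le m$, so $m$ bounds the new spectral flow. Let $s_1\ge s_2\ge\cdots$ be the singular values of $ZP'^{-1}$. At most $n(t)$ of them are $\geq t$, and Weyl's inequality gives $s_1\cdots s_m\ge1$.

In (a), $s_j^{2p}\le A/j$. So $m!\le A^m$, whence $m\le3A$. In (b), if $m>n=n(\frac12)$, then $1\le(1+\|Z\|_\infty)^n\,2^{-(m-n)}$. ∎

**Lemma 2.3.** For every $b$, we have $|\eta(D_b)|+|\eta(\mathcal S)|\le C\int(h^2+|db|)^p$.

*Proof.* We use two standard facts.

First, both eta invariants are conformally invariant in dimension three. Indeed, the kernel dimensions and the Chern–Simons invariant governing their variation are conformally invariant [APS].

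Second, if the metric has bounded geometry and $db$ is bounded together with its derivatives, then both eta invariants are at most $C\,\mathrm{vol}(Y)$ in absolute value [CG, Ra]. To recall why, write $\eta(D)=\pi^{-1/2}\int_0^\infty t^{-1/2}\,\mathrm{Tr}(De^{-tD^2})\,dt$. For $t\le1$ the pointwise trace is uniformly $O(t^{1/2})$, by the local cancellation of [BF]. The part $t\ge1$ is at most $\mathrm{Tr}\,e^{-D^2}$.

Passing to $\tilde g$, we may assume $h=1$. This settles $\mathcal S$. For $D_b$ we change the metric once more and then smooth $b$.

*Choice of scale.* Let $t_0=t_0(K)\le 1$ be smaller than the injectivity radius. Following Fefferman–Phong and Shen, set
$$\ell(x)=\sup\Big\{t\le t_0:\ t^{2p-3}\int_{B(x,t)}|db|^p\le1\Big\}.$$
This function is positive, and it is 1-Lipschitz by inclusion of balls. For $t\le t_0$, Fubini's theorem gives $\mathrm{vol}\{\ell<t\}\le Ct^{2p}\int|db|^p$. Since $2p>3$,
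$$\int\ell^{-3}\le C\int(1+|db|)^p.$$

A Whitney partition of unity gives a smooth function $\ell'$ comparable to $\ell$, with $|\nabla^j\ell'|\le C\ell^{1-j}$. The metric $g'=\ell'^{-2}g$ has bounded geometry and volume $M'\le C\int(1+|db|)^p$. In this metric, $db$ has uniformly bounded $L^p$ norm on unit balls. We work in $g'$ from now on.

*Smoothing.* Let $\square$ be the Hodge Laplacian, and put
$$a=\int_0^1d^*e^{-t\square}db\,dt,\qquad b_1=b-a.$$
By the Gaussian heat kernel bounds, $db_1=e^{-\square}db$ is bounded together with its derivatives. So $|\eta(D_{b_1})|\le CM'$.

The operator taking $db$ to $a$ has kernel bounded by $C\,\mathrm{dist}^{-2}e^{-\mathrm{dist}^2/C}$. By Young's inequality, $a$ is uniformly bounded in $L^q$ on unit balls whenever $\frac1q>\frac1p-\frac13$. This includes $q=2p$ and $q=p/(p-1)$. Hence
$$\int|a|^{2p}\le CM',\qquad |cs(b)-cs(b_1)|=\Big|\int a\wedge(db+db_1)\Big|\le CM'.$$

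By (2.1) and Lemma 2.1, the kernels of $D_b$ and $D_{b_1}$ have dimension at most $CM'$. For $P=D_{b_1}$ and $Z=\gamma(a)$, the same results give $n_0\le CM'$ and $n(t)\le Ct^{-2p}\int|a|^{2p}$. By Lemma 2.2(a), the spectral flow from $D_{b_1}$ to $D_b$ is $O(M')$.

Finally, by [APS], $\eta(D_b)-\eta(D_{b_1})$ is a universal linear combination of this spectral flow, the two kernel dimensions, and $cs(b)-cs(b_1)$. ∎

**Proposition 2.4.** Every configuration $c=(b,\Psi)$ satisfies
$$\Big|\deg c-\frac{cs(b)}{4\pi^2}\Big|+\dim\ker\mathcal H_c\le C\log^2(2+\|\Psi\|_\infty)\int\big(h^2+|db|+|\nabla\Psi|\big)^p.$$

*Proof.* Put $W=h^2+|db|+|\nabla\Psi|$, and write $\mathcal H_t=\mathcal H_{(b,t\Psi)}=\mathcal H_0+tZ$ for $0\le t\le1$. The Clifford relations give
$$(D_bB+B\mathcal S)(\beta,f)=i\sum_j\gamma_j(\gamma(\beta)+if)\nabla_j\Psi .$$
So $\mathcal H_0Z+Z\mathcal H_0$ has order zero and is bounded pointwise by $C|\nabla\Psi|$. Together with the Weitzenböck formulas, this gives
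$$\|\mathcal H_tv\|^2\ge\|\nabla v\|^2+t^2\|Zv\|^2-C\int W|v|^2.$$

By Lemma 2.1, a number $n=C\int W^p$ bounds the number of eigenvalues of $\mathcal H_t$ in $[-1,1]$. It also bounds the dimension of any space on which $\|\mathcal H_tv\|\le t\|Zv\|$. Apply Lemma 2.2(b) to the perturbation $-\frac t2Z$ of $\mathcal H_t$. The spectral flow from $\mathcal H_t$ to $\mathcal H_{t/2}$ is then $O(n\log(2+\|\Psi\|_\infty))$.

After $O(\log(2+\|\Psi\|_\infty))$ halvings we have $t\|Z\|_\infty\le\frac12$, and the remaining spectral flow to $\mathcal H_0$ is at most $n$. Now use (2.2) and Lemma 2.3. ∎

## 3. Max-min values

### Input from Floer theory

For a one-form $\nu$, consider
$$\mathfrak a_\nu(b,\Psi)=\tfrac12cs(b)-\int\nu\wedge db+\tfrac12\int\langle D_b\Psi,\Psi\rangle .$$
Its critical points solve
$$*db=*d\nu-\tau(\Psi),\qquad D_b\Psi=0,\tag{3.1}$$
where $\langle\tau(\Psi),\beta\rangle=\frac12\langle\gamma(\beta)\Psi,\Psi\rangle$ and $|\tau(\Psi)|=\frac12|\Psi|^2$. A solution is *reducible* if $\Psi=0$. The theory is unchanged by the constant rescaling $(g,\Psi)\mapsto(t^2g,\Psi/t)$.

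Fix $g$, and let $\nu$ range over a finite-dimensional space. For a small generic abstract perturbation $\mathfrak p$, the functional $\mathfrak a_\nu+\mathfrak p$ defines the cochain complex of $\widehat{HM}^*$ [KM]. Let $m_\sigma(\nu,\mathfrak p)$ be the maximum, over cocycles representing $\sigma$, of the least action of a generator in the cocycle. We use the following standard facts; see [T, §§3–4], [CHR, §2] and [Su, §5].

**(F1)** As $(\nu',\mathfrak p)\to(\nu,0)$, the numbers $m_\sigma(\nu',\mathfrak p)$ converge to a limit $m_\sigma(\nu)$, which is continuous in $\nu$. If $U\sigma\ne0$, then $m_{U\sigma}\ge m_\sigma$.

Both statements come from the energy identity. The map $U$ counts broken gradient trajectories, along which the action is monotone. For continuation trajectories, monotonicity holds up to an error that tends to zero with the change in the perturbation.

A **carrier** of $\sigma$ at $\nu$ is a limit, modulo gauge, of configurations underlying generators that realize $m_\sigma(\nu_n,\mathfrak p_n)$, where $(\nu_n,\mathfrak p_n)\to(\nu,0)$. It solves (3.1) and has action $m_\sigma(\nu)$. By Seiberg–Witten compactness, carriers exist, and the carriers over a compact set of $\nu$ form a compact set.

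**(F2)** A carrier $c$ of a class of degree $k$ satisfies $\deg c-k\le\dim\ker\mathcal H_c+C$, where $C$ depends only on $Y$. If $c$ is irreducible, the same bound holds for $|\deg c-k|$.

Indeed, the degree of an irreducible generator is given by the spectral flow of its perturbed Hessian. For a reducible generator, that spectral flow gives a lower bound for the degree [CHR, §2.2]. In the limit, at most $\dim\ker\mathcal H_c$ eigenvalues reach zero.

In particular, for fixed $(g,\nu)$, all carriers of classes of sufficiently large degree are reducible.

**(F3)** The map $U$, which has degree $-2$, is an isomorphism in all sufficiently large degrees ([KM]; see [CHR, §3]).

The next lemma removes any need for genericity of $\nu$.

**Lemma 3.1.** Let $\nu_t=\nu_0+t\dot\nu$. Then $m_\sigma(\nu_t)$ is locally Lipschitz in $t$. Where its derivative exists, it equals $-\int\dot\nu\wedge db$ for some carrier $(b,\Psi)$ at $\nu_t$.

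*Proof.* Let $t_n\to t$, and let $c_n$ be carriers at $\nu_{t_n}$. A subsequence converges in Coulomb gauge to a carrier $c$ at $\nu_t$. We have
$$m_\sigma(\nu_{t_n})-m_\sigma(\nu_t)=-(t_n-t)\int\dot\nu\wedge db_n+\big(\mathfrak a_{\nu_t}(c_n)-\mathfrak a_{\nu_t}(c)\big).$$

On the $H^{1/2}$ completion of the slice $d^*b=0$, the functional $\mathfrak a_{\nu_t}$ is a continuous cubic polynomial, since $H^{1/2}\subset L^3$. Its Hessian at $c$ is Fredholm of index zero, and its gradient at $c_n$ is $O(|t_n-t|)$. By the Łojasiewicz–Simon inequality [FM, Theorem 1], the last bracket is $O(|t_n-t|^{1+\epsilon})$ for some $\epsilon>0$. So all Dini derivatives have the stated form, and they are locally bounded. ∎

### Contact perturbations

Let $q$ be a metric on $\xi$ with area form $d\lambda$, extended by zero on $R$. Put
$$g_\rho=\lambda^2+\rho\,q .$$
Then $|\lambda|=1$, $*\lambda=\rho\,d\lambda$ and $\mathrm{vol}(g_\rho)=\rho V$. The adapted metric of [T, CHR, Su] is $g_{1/2}$.

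Take $\nu=s\lambda+\mu$. For a carrier of a class of degree $k$, set
$$r=s/\rho,\qquad E=\int\lambda\wedge db,\qquad \Delta=cs(b)-2\int\mu\wedge db-4\pi^2k .$$
For $\rho=\frac12$, the number $r$ is Taubes's parameter, and $E$ is the energy of [Su] up to an additive constant. Define
$$s_k=2\pi\sqrt{k/V},\qquad v(s)=\frac{2\pi^2k-m_\sigma(s\lambda+\mu)}{s}.$$
The definition of $\mathfrak a_\nu$ and Lemma 3.1 give
$$m_\sigma=2\pi^2k+\frac\Delta2-sE,\qquad E-v=\frac{\Delta}{2s},\qquad v'=\frac{\Delta}{2s^2}.\tag{3.2}$$
The first two identities hold for every carrier. The third holds for some carrier at almost every $s$.

When $\mu=0$, a reducible carrier has $db=s\,d\lambda$, and hence
$$E=sV,\qquad m_\sigma=-\tfrac12s^2V,\qquad \Delta=(s^2-s_k^2)V,\qquad v=s_kV+\frac{(s-s_k)^2V}{2s}.\tag{3.3}$$

**Lemma 3.2.** Suppose $(g_\rho,h)$ is $K$-bounded, $|\mu|,|d\mu|\le K$, and $r\ge1$. Put $M=\int h^4\,d\mathrm{vol}_{g_\rho}$ and $\Lambda=\log^2(2+\max h)$, and fix $\theta\in(\frac34,1)$. Every carrier satisfies
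$$\|db\|^2+\|\nabla\Psi\|^2\le Cr(|E|+M),\tag{3.4}$$
$$\Delta\le C\Lambda\, r^\theta M^{1-\theta}(|E|+M)^\theta.\tag{3.5}$$
For irreducible carriers, (3.5) holds for $|\Delta|$. The constants depend only on $K$, $\theta$ and $(Y,\xi,\Gamma,I)$.

*Proof.* Pair (2.1) with $\Psi$, and substitute $\tau(\Psi)=r\lambda+*d\mu-*db$. This gives
$$\|\nabla\Psi\|^2+2\|db\|^2=2rE+2\langle db,d\mu\rangle-\tfrac14\int\mathrm{scal}\,|\Psi|^2.\tag{3.6}$$
Since $|\mathrm{scal}|\le Ch^2$ and $\frac12|\Psi|^2\le r+K+|db|$, Cauchy–Schwarz gives (3.4).

The pointwise form of the same computation is
$$\tfrac12d^*d|\Psi|^2\le C(r+h^2)|\Psi|^2-\tfrac12|\Psi|^4.$$
So $\|\Psi\|_\infty^2\le C(r+\max h^2)$ by the maximum principle.

Choose $p\in(\frac32,2\theta)$. By Hölder's inequality and (3.4), the right side of Proposition 2.4 is at most
$$C\Lambda\log^2(2+r)\,M^{1-p/2}\big(r(|E|+M)\big)^{p/2}.$$
This is bounded by the right side of (3.5), and so is $|\int\mu\wedge db|\le KM^{1/2}\|db\|$. Now apply (F2). ∎

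Let $A_\rho$ be Taubes's canonical connection on $\xi$ for the metric $g_\rho$. It is characterized by the condition that $\psi_0=(1,0)$ is a harmonic spinor of $\mathbb C\oplus\xi$. Put
$$w_\rho=\frac i{2\pi}\int\lambda\wedge F_{A_\rho}.$$

**Lemma 3.3.** (a) With a universal constant $C$,
$$|w_\rho-\mathrm{Ru}(\lambda)|\le C\int\big(|\mathcal L_Rq|_q+\rho^{-1}\big)\,\lambda\wedge d\lambda.$$

(b) If $\lambda$ is nondegenerate, $q$ is generic and $\mu=0$, then $\lim_{s\to\infty}v(s)=2\pi c_\sigma(\lambda)+\pi w_\rho$.

*Proof.* (a) Let $\nabla^\xi$ be the projection of the Levi-Civita connection to $\xi$. The associated spin-c connection has $\nabla\psi_0\perp\psi_0$. Differentiating $\gamma(\lambda)\psi_0=\psi_0$ gives $\nabla\psi_0=\frac12\gamma(\nabla\lambda)\psi_0$. Since $d^*\lambda=0$ and $*d\lambda=\lambda/\rho$, we get $D\psi_0=-\psi_0/(2\rho)$. Hence $A_\rho=\nabla^\xi-i\lambda/\rho$.

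For sections $X,X'$ of $\xi$,
$$g_\rho(\nabla^\xi_RX-[R,X],X')=\tfrac12(\mathcal L_Rg_\rho)(X,X')+\tfrac12d\lambda(X,X').$$
So the linearized flow turns at speed at most $C(|\mathcal L_Rq|_q+\rho^{-1})$ relative to $A_\rho$. Use $A=A_\rho$ in the definition of $\mathrm{Ru}$, and the invariance of $\lambda\wedge d\lambda$.

(b) By [CHR, Proposition 2.6], along the max-min family of Taubes's equations one has $i\int\lambda\wedge F_A\to2\pi c_\sigma(\lambda)$. Here the determinant connection is written as the canonical connection plus $2A$. Apply this to $\lambda/(2\rho)$, whose adapted metric is a constant multiple of $g_\rho$.

In our notation $db=iF_A+\frac i2F_{A_\rho}$, and those equations are (3.1) with $\nu=s\lambda+\mu_0$ for a fixed one-form $\mu_0$. Along the family, $dm_\sigma/ds=-E$. Therefore
$$-m_\sigma(s\lambda+\mu_0)/s\longrightarrow2\pi c_\sigma(\lambda)+\pi w_\rho .$$

It remains to remove $\mu_0$. Consider carriers at $s\lambda+t\mu_0$ for $0\le t\le1$, with constants independent of $s$ and $t$. Since $|E|\le C\|db\|$, (3.4) gives $\|db\|=O(s)$. Lemma 3.1 then gives $m_\sigma(s\lambda+t\mu_0)=O(s)$.

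For large $s$ these carriers are irreducible, because a reducible one would have $\Delta\sim s^2V$, contrary to (3.5). By (3.2) and (3.5),
$$s|E|\le Cs+Cs^\theta(|E|+1),$$
so $E=O(1)$. Now (3.4) gives $\|db\|=O(\sqrt s)$. By Lemma 3.1 again, $m_\sigma(s\lambda+\mu_0)-m_\sigma(s\lambda)=O(\sqrt s)$. ∎

## 4. The main estimate

A **$K$-control** for $\lambda$ is a metric $q$ on $\xi$ with area form $d\lambda$, together with a smooth function $h\ge1$, such that:

1. $|(h^{-1}R)^j\log h|\le K$ and $|(h^{-1}\mathcal L_R)^jq|_q\le K$ for $1\le j\le N+2$;
2. the integral of $h\lambda$ over each closed Reeb orbit is at least $1/K$;
3. $\int h^4\,\lambda\wedge d\lambda\le2V$.

Only derivatives along the flow are restricted.

**Lemma 4.1.** There is $K'$, depending only on $K$, with the following property. For any $K$-control, $(g_\rho,h)$ is $K'$-bounded for all sufficiently large $\rho$. The threshold for $\rho$ may depend on the control.

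*Proof.* By compactness it suffices to check the bounds at points $y_n\to y$ for parameters $\rho_n\to\infty$.

Parametrize the orbit of $y$ by $t=\int h\lambda$. By condition 2, the segment $|t|\le1/(3K)$ is embedded. It has a flow-box neighbourhood with $\lambda=dz+\frac12(x_1dx_2-x_2dx_1)$. Substitute $x=x(y_n)+\rho_n^{-1/2}x'$. Then $h^2g_{\rho_n}$ converges smoothly on compact subsets of $\mathbb R^2\times\{|t|\le1/(3K)\}$ to
$$dt^2+h(t)^2\sum q_{ij}(t)\,dx'_i\,dx'_j,$$
where $h$ and $q$ are evaluated along the orbit. Likewise $h$ converges to $h(t)$.

Make the limit metric Euclidean at $t=0$ by a linear change of $x'$. By condition 1, it is then uniformly positive definite, and its coefficients and $d\log h$ have derivatives bounded in terms of $K$. These bounds hold on an embedded chart of definite size. They give the required curvature and injectivity radius bounds at $y_n$ for large $n$. ∎

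**Proposition 4.2.** If $\lambda$ has a $K$-control $(q,h)$, then all classes of sufficiently large degree satisfy
$$\big|e_\sigma(\lambda)+\tfrac12\mathrm{Ru}(\lambda)\big|\le C\,V\log^2(2+\max h).$$
The constant $C$ depends only on $K$ and $(Y,\xi,\Gamma,I)$.

*Proof.* Let $k=I(\sigma)$. Take $\mu=0$ and $\theta=\frac78$, and use the metric $g_\rho$ with
$$\rho=s_k/\kappa.$$
The constant $\kappa\ge2$ is chosen in Step 1, and has the same dependence as $C$. Take $k$ so large that Lemma 4.1 applies and $\rho/\Lambda$ is large. We will show
$$\big|c_\sigma(\lambda)+\tfrac12w_\rho-\sqrt{kV}\big|\le C\Lambda V.\tag{4.1}$$
This suffices, since $|\mathcal L_Rq|_q\le Kh$ and Lemma 3.3(a) give $|w_\rho-\mathrm{Ru}(\lambda)|\le CV$.

The proof of (4.1) uses only that $(g_\rho,h)$ is $2K'$-bounded and that $M\le3\rho V$. For fixed $k$, these properties persist under small smooth perturbations of $(\lambda,q)$, and both sides of (4.1) are continuous. So we may assume that $\lambda$ is nondegenerate and $q$ is generic.

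**Step 1: all carriers at $s=\rho$ are reducible.** Here $r=1$. From (3.4) and $|E|\le M^{1/2}\|db\|$ we get $|E|\le CM$. By (3.2) and (3.5), every class $\sigma'$ satisfies
$$m_{\sigma'}(\rho\lambda)\le2\pi^2I(\sigma')+C_1\rho^2V.$$
If $\sigma$ has an irreducible carrier, then also $m_\sigma(\rho\lambda)\ge2\pi^2k-C_1\rho^2V$. The constant $C_1$ does not depend on $\kappa$.

Take $\sigma'=U^{\lceil k/4\rceil}\sigma$, which is nonzero by (F3) and has degree at most $k/2$. By (F1), the two inequalities imply $\pi^2k\le2C_1\rho^2V$. Since $4\pi^2k=\kappa^2\rho^2V$, this is impossible for $\kappa=2+\sqrt{8C_1}$.

**Step 2: the last reducible parameter.** A reducible carrier at $s\ge\rho$ satisfies $s^2-s_k^2\le C\Lambda s^2/\rho$, by (3.3) and (3.5). Hence $s\le s_k+C\Lambda$. So there is a largest parameter $s_*$ with a reducible carrier, and
$$\rho\le s_*\le s_k+C\Lambda,\qquad v(s_*)=s_kV+\frac{(s_*-s_k)^2V}{2s_*}\le C\rho V.\tag{4.2}$$

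**Step 3: $v$ is almost constant after $s_*$.** For $s>s_*$ all carriers are irreducible. By (3.2) and (3.5),
$$|E-v|\le C\Lambda\rho^{-1}(s/\rho)^{-1/8}(|E|+\rho V).$$
Since $\rho/\Lambda$ is large, $|E|+\rho V\le2(|v|+\rho V)$. Therefore, almost everywhere,
$$|v'|\le C\Lambda\rho^{-2}(s/\rho)^{-9/8}(|v|+\rho V).$$
The coefficient has integral at most $C\Lambda/\rho$ over $[\rho,\infty)$. Gronwall's inequality and (4.2) give
$$|v(s)-v(s_*)|\le C\Lambda V\qquad(s\ge s_*).\tag{4.3}$$

**Step 4: the initial value.** By (4.2), $v(s_*)\ge s_kV$. If $s_*\ge s_k$, then (4.2) also gives $v(s_*)\le s_kV+C\Lambda V$.

Suppose instead that $s_*<s_k$. Keeping the metric fixed, use (F3) to write $\sigma=U^j\sigma'$, with $j$ so large that all carriers of $\sigma'$ at $s_k\lambda$ are reducible. By (F1), $m_\sigma(s_k\lambda)\ge-\frac12s_k^2V$. This says that $v(s_k)\le s_kV$. By (4.3), we again have $v(s_*)\le s_kV+C\Lambda V$.

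Thus $|v(s)-s_kV|\le C\Lambda V$ for all $s\ge s_*$. Since $s_kV=2\pi\sqrt{kV}$, Lemma 3.3(b) gives (4.1). ∎

**Proof of Theorem A.** Any $q$, together with $h=1$, is a $K$-control for some $K$. Apply Proposition 4.2. ∎

Steps 3 and 4 also give $E=2\pi\sqrt{kV}+O(1)$ for every $s>s_*$. So in the stretched metric, Sun's energy estimate holds with exponent $\frac12$ in place of $\frac1{126}$.

**Proof of Theorem C.** Take $\rho=\frac12$, $h=1$ and $\theta=\frac34+\epsilon$, where we may assume $\theta<1$. Constants now depend on the metric and on $\mu$.

For $s\ge1$, (3.6) and $E^2\le\rho V\|db\|^2$ give $-C\le E\le sV+C$. So the right side of (3.5) is $O(s^{2\theta})$. Reducible solutions have action $m_{\rm red}(s)=-\frac12s^2V+O(s)$ and $\Delta=(s^2-s_k^2)V+O(s)$.

Put $s_\pm=s_k\pm C_2s_k^{2\theta-1}$ with $C_2$ large. By (3.5), there are no reducible carriers for $s\ge s_+$. An irreducible carrier at $s\in[1,s_-]$ would have
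$$m_\sigma-m_{\rm red}\ge\tfrac12(s_k^2-s^2)V-Cs^{2\theta}\ge1.$$
For large $k$, the carriers at $s=1$ are reducible. As in [Su], continuity then forces $m_\sigma=m_{\rm red}$ on $[1,s_-]$, with no irreducible carriers there. In particular, $v(s_-)=s_kV+O(s_k^{2\theta-1})$.

For $s\ge s_-$, carriers of both kinds satisfy $|\Delta|\le Cs^\theta(|E|+s_k)^\theta$. By (3.2), $|E|+s_k\le2(|v|+s_k)$ for large $k$. As long as $|v|\le2s_kV$, we therefore have
$$|v'|\le Cs^{\theta-2}s_k^\theta,\qquad |E-v|\le Cs_k^{2\theta-1}.$$
The first bound integrates over $[s_-,\infty)$ to $O(s_k^{2\theta-1})=o(s_k)$, so $|v|\le 2s_kV$ persists. Hence $E=s_kV\,(1+O(k^{\theta-1}))$ for all $s\ge s_-$. Squaring proves the theorem. ∎

## 5. Proof of Theorem B

The two sides of Proposition 4.2 scale differently. If $\lambda/L$ had a $K$-control with $h\le L$ and $K$ independent of $L$, we would get an error $O(L^{-1}\log^2L)$ for $\lambda$. We will construct such controls for two forms that lie above and below $\lambda$.

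### 5.1 Comparison by ball packings

Let $0<f_0\le f_1$ be smooth functions on $Y$. Suppose that finitely many disjoint closed balls of capacities $w_i$ embed symplectically in the region $\{f_0<t<f_1\}$ of the symplectization $((0,\infty)\times Y,\,d(t\lambda))$. If $d_i\ge0$ are integers, $2j=\sum d_i(d_i+1)$, and $U^j\sigma\ne0$, then
$$c_\sigma(f_1\lambda)\ge c_{U^j\sigma}(f_0\lambda)+\sum d_iw_i.\tag{5.1}$$

This is the inequality of [CHR, §3]. The complement of the balls induces a map that does not increase action, given by
$$\sigma\mapsto\sum U^{j_1+\dots+j_n}\sigma\otimes\zeta_{j_1}\otimes\dots\otimes\zeta_{j_n}.$$
Here $\zeta_j$ generates $ECH_{2j}(S^3)$, and has spectral invariant $dw$ on a ball of capacity $w$ when $2j=d(d+1)$. The formula for nonconstant $f_0,f_1$ follows from the constant case by composing with product cobordisms. Degenerate forms and touching graphs are covered by continuity.

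**Lemma 5.1.** Let $V_0,V_1$ be the contact volumes of $f_0\lambda,f_1\lambda$. Let $(w_i)$ be a sequence of positive numbers with $\sum w_i^2=V_1-V_0$ and $S=\sum w_i<\infty$. Suppose that any finitely many of these balls, after arbitrarily slight shrinking, embed as above. Then, as $I(\sigma)\to\infty$,
$$\limsup e_\sigma(f_0\lambda)\le\limsup e_\sigma(f_1\lambda)+2S,$$
and the same holds with $\liminf$ on both sides.

*Proof.* For $t>0$ put $d_i=\lfloor tw_i\rfloor$, of which finitely many are nonzero, and define $j$ as above. Then
$$\sum d_iw_i\ge t(V_1-V_0)-S,\qquad |2j-t^2(V_1-V_0)|\le tS.$$
Let $k_1=I(\sigma)$ and $k_0=k_1-2j$. Suppose $k_l=t^2V_l$ for one $l\in\{0,1\}$. For the other index we then have $|\sqrt{k_lV_l}-tV_l|\le S$. So (5.1) gives
$$e_\sigma(f_1\lambda)\ge e_{U^j\sigma}(f_0\lambda)-2S.$$
By (F3), either $\sigma$ or $U^j\sigma$ can be prescribed as an arbitrary class of large degree, and the degree of the other then also tends to infinity. This gives both assertions. ∎

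### 5.2 Long flow boxes

Assume from now on that the closed orbits of $\lambda$ have measure zero.

For positive quadratic forms on a plane, put $\mathrm d(Q,Q')=\max_{X\ne0}|\log(Q(X)/Q'(X))|$. On forms of determinant one, this is the hyperbolic distance up to normalization. Fix a metric $q_0$ on $\xi$ with area form $d\lambda$, and a constant $\alpha$ with $\mathrm d(\phi_t^*q_0,q_0)\le\alpha|t|$.

On $\mathbb R^2$, write $u=\pi|x|^2$, let $\vartheta$ be the polar angle, and let $D(a)=\{u\le a\}$.

**Lemma 5.2.** For any $T,\delta>0$ there are finitely many disjoint embedded boxes $D(a_i)\times[0,T]\subset Y$, with $\max a_i$ as small as desired, such that:

- $\lambda=dz+\frac{u}{2\pi}d\vartheta$ on each box;
- $(1-\delta)V\le T\sum a_i\le V$;
- identifying $\xi\cong TY/R\cong\mathbb R^2$ in each box, $\mathrm d(q_0(x,z),q_0(0,z))\le1$, and the matrices $q_0(0,0)$ and $q_0(0,T)$ are inverse to each other.

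*Proof.* Choose a finite union $\Sigma$ of disjoint transverse discs that meets every orbit in bounded time. Its return map preserves $d\lambda$ and is aperiodic almost everywhere. By the Kakutani–Rokhlin construction, there is a Borel subset of $\Sigma$ that almost every orbit meets, with all return times as large as we wish.

Cut each return segment into as many pieces of length $T+\epsilon$ as fit, with $\epsilon$ small. This gives Borel sets $S_j\subset\phi_{j(T+\epsilon)}(\Sigma)$ whose forward orbit segments of length $T$ are embedded, pairwise disjoint, and fill volume greater than $(1-\delta)V$. By inner regularity, we may take finitely many $S_j$, compact and interior to the discs. The flow is then an embedding on $O\times[-\epsilon',T+\epsilon']$, for some $\epsilon'>0$ and some neighbourhood $O$ of $\bigsqcup S_j$ in the disjoint union of these discs.

Take area-preserving coordinates on the discs. At $y\in O$, let $Q_y$ be the hyperbolic midpoint of $q_0(y)$ and $(\phi_T^*q_0)(y)$. The $Q_y$-round ellipses centred at $y$ have bounded eccentricity. By Vitali's theorem, finitely many disjoint and arbitrarily small such ellipses fill as much of $O$ as we wish.

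On each ellipse, choose centred linear symplectic coordinates in which $Q_y$ is the identity. The two endpoint matrices are then inverse to each other. Also $\lambda=dz+\frac u{2\pi}d\vartheta+df(x)$, with $f(0)=0$ and $|f|<\epsilon'$. Replace $z$ by $z+f$. The remaining bound on $q_0$ holds when the ellipses are small enough. ∎

### 5.3 Inserting quarter turns

Fix $L\ge2$ and put $\delta=L^{-4}/10$. Take $T$ large in terms of $L$, and then take boxes from Lemma 5.2 with all $a_i$ small.

Let $H_0$ be a smooth convex function on $[0,1]$, with $H_0'=-\frac14$ on $[0,1-\delta]$ and $H_0=0$ on $[1-\delta/2,1]$. Let $\chi$ be a fixed smooth function, positive on $(0,1)$ and zero elsewhere, with integral 1. On a box with cross-section $D(a)$, put $H(u)=aH_0(u/a)$ and
$$\lambda_\pm=\big(1\pm\chi(z)H(u)\big)\,dz+\frac u{2\pi}\,d\vartheta .$$
Outside the boxes put $\lambda_\pm=\lambda$. In a box, the Reeb fields are
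$$R_\pm=\frac{\partial_z\mp2\pi\chi H'\,\partial_\vartheta}{1\pm\chi\,(H-uH')},$$
and the denominator lies in $[\frac12,2]$.

Fix a sign. Let $\Phi_z$ be the holonomy from the bottom of a box to height $z$, and put $\Phi=\Phi_T$. The map $\Phi$ preserves area and $u$. It is a quarter turn for $u\le(1-\delta)a$, and the identity for $u\ge(1-\delta/2)a$. Its derivative is bounded in terms of $\delta$ alone. The contact volumes satisfy $|V_\pm-V|\le\sum a_i^2\le V/T$.

**The spectral error changes little.** Over a box, use $u'=tu$ as a coordinate on the symplectization, so that $t\lambda=t\,dz+\frac{u'}{2\pi}d\vartheta$. For small $a$, the hypersurfaces $t=1\pm\chi(z)H(u')$ are graphs over the box. They identify $\lambda_\pm$ with forms $f_\pm\lambda$, where $f_-\le1\le f_+$. We use this identification to define $e_\sigma(\lambda_\pm)$.

In the symplectic coordinates $t'=\pm(t-1)/\chi(z)$ and $z'=\pm\int_0^z\chi$, the region between either hypersurface and $\{t=1\}$ is
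$$\{0<t'<H(u'),\ \ 0<\pm z'<1\}.$$
A disc with coordinate $\zeta\in\mathbb C$ has an area-preserving embedding in the half-strip $\{t'>0,\ 0<\pm z'<1\}$ with $t'\le\pi|\zeta|^2+\epsilon$, for any $\epsilon>0$ (Traynor's trick). So the region contains a copy of every compact subset of the concave toric domain $\{\pi|\zeta|^2<H(u')\}$. The region and the toric domain have the same volume.

The weight expansion fills this toric domain by balls. Their capacities sum to at most the sum of its two axis intercepts [H, §3.1 and Lemma 3.6], hence to at most $2a$. So Lemma 5.1 applies with $S\le2\sum a_i\le2V/T$, and gives
$$\limsup e_\sigma(\lambda)\le\limsup e_\sigma(\lambda_+)+\frac{4V}T,\qquad
\liminf e_\sigma(\lambda)\ge\liminf e_\sigma(\lambda_-)-\frac{4V}T.\tag{5.2}$$

**The Ruelle invariant changes little.** In each box, identify both $TY/R$ and $TY/R_\pm$ with the tangent planes of the slices $\{z=\text{const}\}$. This identifies the two contact plane bundles globally. Choose a metric and a connection $A$ on this bundle that are standard in the coordinates of every box. Then the curvature terms in $\mathrm{Ru}(\lambda)$ and $\mathrm{Ru}(\lambda_\pm)$ agree. Orbits that never meet a box also contribute equally.

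Let $\Sigma_0$ be the union of the bottom discs. For almost every $x\in\Sigma_0$, let $t(x)$ be the first return time, and let $\Theta(x)$ be the number of turns made by $\partial_{x_1}$ until that time. Both functions are integrable. The number of turns over $n$ returns is the Birkhoff sum of $\Theta$, up to an error of at most $n$. So the Birkhoff averages satisfy $|\mathrm{rot}_A\cdot\bar t-\bar\Theta|\le1$. Integrating over $\Sigma_0$, the orbits through $\Sigma_0$ contribute $\int_{\Sigma_0}\Theta\,d\lambda$ to $\mathrm{Ru}(\lambda)$, up to an error of at most $\sum a_i$.

The same holds for $\lambda_\pm$, with a function $\Theta_\pm$. While crossing a box under the new flow, the vector $\partial_\vartheta$ makes at most a quarter turn, so every vector makes less than one turn. Hence $|\Theta_\pm-\Theta\circ\Phi|\le2$. Since $\Phi$ preserves area,
$$|\mathrm{Ru}(\lambda_\pm)-\mathrm{Ru}(\lambda)|\le4\sum a_i\le4V/T.\tag{5.3}$$

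### 5.4 Controls for the modified forms

**Lemma 5.3.** There is $K$, depending only on $(\lambda,q_0)$, such that for every $L\ge 2$ and all sufficiently large $T$, the forms $\lambda_\pm/L$ have $K$-controls with $h\le L$.

*Proof.* **The metric.** Straighten the new flow in a box by the coordinates $(x,z)\mapsto(\Phi_z(x),z)$. A metric on $TY/R_\pm$ is then a family, indexed by $x$, of paths of quadratic forms parametrized by $z$. It is flow-invariant when these paths are constant. To match $q_0$ outside the box, the path at $x$ must join
$$Q_0(x)=q_0(x,0)\qquad\text{to}\qquad Q_1(x)=(d\Phi_x)^*q_0(\Phi(x),T).$$

A quarter turn conjugates a symmetric matrix of determinant one to its inverse. So Lemma 5.2 gives
$$\mathrm d(Q_0,Q_1)\le2\qquad\text{for }u\le(1-\delta)a.$$
Everywhere, $\mathrm d(Q_0,Q_1)\le\alpha T+C_\delta$. This is because $q_0(\cdot,0)$ and $q_0(\cdot,T)$ lie within $\alpha T/2+1$ of the identity, and $d\Phi$ is bounded in terms of $\delta$.

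Take $T\ge C_\delta$, and join $Q_0$ to $Q_1$ by the hyperbolic geodesic at constant speed. On the collar $u\ge(1-\delta/2)a$, where $\Phi_z$ is the identity, interpolate linearly to $q_0$ with a cutoff depending only on $u$. Such interpolation preserves Lipschitz bounds in $z$ for the distance $\mathrm d$.

Extending by $q_0$, we obtain a continuous metric that is $2(\alpha+1)$-Lipschitz along the flow $\phi_t^\pm$ of $R_\pm$. On the sets $\{u\le(1-\delta)a,\ 1\le z\le T\}$, it is $(2/T)$-Lipschitz along the flow.

Approximate it within $\mathrm d$-distance $1/T$ by a smooth metric $q'$, and put $\bar q=\int\chi(t)(\phi_t^\pm)^*q'\,dt$. For $j\ge1$,
$$\mathcal L_{R_\pm}^j\bar q=(-1)^j\int\chi^{(j)}(t)\big((\phi_t^\pm)^*q'-q'\big)\,dt.$$
Let $q$ be the conformal multiple of $\bar q$ with area form $d\lambda_\pm$. This area form is flow-invariant. Hence, for $1\le j\le N+2$,
$$|\mathcal L^j_{R_\pm}q|_q\le C\ \text{ everywhere},\qquad |\mathcal L^j_{R_\pm}q|_q\le C/T\ \text{ on }\{u\le(1-\delta)a,\ 1\le z\le T-1\},\tag{5.4}$$
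where $C$ depends only on $\alpha$.

**The weight.** Choose cutoffs $\chi_1(u)$ and $\chi_2(z)$ with values in $[0,1]$ as follows. The function $\chi_1$ equals 1 for $u\le(1-2\delta)a$ and 0 for $u\ge(1-\delta)a$. The function $\chi_2$ is supported in $[2,T-2]$, equals 1 on $[3L,T-3L]$, and satisfies $|\chi_2^{(j)}|\le CL^{-j}$.

Put $\ell=1+(L-1)\chi_1\chi_2$ in the boxes, and $\ell=1$ elsewhere. We claim that $q/L$ and $h=L/\ell$ form a control for $\lambda_\pm/L$.

*Condition 1.* The Reeb field of $\lambda_\pm/L$ is $LR_\pm$, so the relevant operators are $\ell R_\pm$ and $\ell\mathcal L_{R_\pm}$. The functions $\ell^{j-1}R_\pm^j\ell$, for $j\geq1$, are bounded independently of $L$. Each $(\ell R_\pm)^j\log\ell$ is a polynomial in these functions. Each $(\ell\mathcal L_{R_\pm})^jq$ is a combination of the tensors $\ell^i\mathcal L_{R_\pm}^iq$, $1\le i\le j$, with such polynomials as coefficients. By (5.4), these tensors are uniformly bounded once $T\ge L^{N+2}$.

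*Condition 2.* We need a lower bound for the integral of $\lambda_\pm/\ell$ over a closed orbit. An orbit that avoids the boxes is an orbit of $\lambda$, with $\ell=1$ along it. Any other orbit contains a segment $1\le z\le2$, which contributes 1.

*Condition 3.* The set $\{h=1\}$ has $\lambda_\pm$-volume at least $(1-2\delta)(1-6L/T)(1-\delta)V$. Recall that $\delta=L^{-4}/10$ and $|V_\pm-V|\le V/T$. So for large $T$, its complement has volume at most $L^{-4}V_\pm$. Since $h\le L$, we get $\int h^4\lambda_\pm\wedge d\lambda_\pm\le2V_\pm$. This inequality is invariant under rescaling of the contact form. ∎

### 5.5 Conclusion

Apply Proposition 4.2 to $\lambda_\pm/L$, whose contact volume is $V_\pm/L^2$, and multiply by $L$. By Lemma 5.3,
$$\limsup_{I(\sigma)\to\infty}\big|e_\sigma(\lambda_\pm)+\tfrac12\mathrm{Ru}(\lambda_\pm)\big|\le\frac{CV\log^2(2+L)}{L},$$
with $C$ independent of $L$ and $T$. Combining this with (5.2) and (5.3) gives
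$$\limsup_{I(\sigma)\to\infty}\big|e_\sigma(\lambda)+\tfrac12\mathrm{Ru}(\lambda)\big|\le\frac{CV\log^2(2+L)}{L}+\frac{6V}{T}.$$
Let $T\to\infty$, and then $L\to\infty$. This proves Theorem B. ∎

## References

[APS] M. Atiyah, V. Patodi, I. Singer, *Spectral asymmetry and Riemannian geometry I–III*, Math. Proc. Cambridge Philos. Soc. 77–79 (1975–76).

[B1] G. Beiner, *Infinite ECH capacities and Anosov flows*, arXiv:2606.28316.

[B2] G. Beiner, *The ECH and alternative ECH capacities of closed symplectic 4-manifolds*, arXiv:2608.19042.

[BF] J.-M. Bismut, D. Freed, *The analysis of elliptic families II*, Comm. Math. Phys. 107 (1986).

[Bo] J. Bochi, *Genericity of zero Lyapunov exponents*, Ergodic Theory Dynam. Systems 22 (2002).

[CG] J. Cheeger, M. Gromov, *Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss–Bonnet theorem for open manifolds*, J. Differential Geom. 21 (1985).

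[CHR] D. Cristofaro-Gardiner, M. Hutchings, V. Ramos, *The asymptotics of ECH capacities*, Invent. Math. 199 (2015); arXiv:1210.2167.

[CS] D. Cristofaro-Gardiner, N. Savale, *Sub-leading asymptotics of ECH capacities*, Selecta Math. 26 (2020); arXiv:1811.00485.

[E] O. Edtmair, *Packing stability and the subleading asymptotics of symplectic Weyl laws*, arXiv:2509.15390.

[FM] P. Feehan, M. Maridakis, *Łojasiewicz–Simon gradient inequalities for analytic and Morse–Bott functions on Banach spaces*, arXiv:1510.03817.

[H] M. Hutchings, *ECH capacities and the Ruelle invariant*, J. Fixed Point Theory Appl. 24 (2022); arXiv:1910.08260.

[KM] P. Kronheimer, T. Mrowka, *Monopoles and three-manifolds*, Cambridge University Press, 2007.

[Ra] M. Ramachandran, *Von Neumann index theorems for manifolds with boundary*, J. Differential Geom. 38 (1993).

[Su] W. Sun, *An estimate on energy of min-max Seiberg–Witten Floer generators*, arXiv:1801.02301.

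[T] C. H. Taubes, *The Seiberg–Witten equations and the Weinstein conjecture*, Geom. Topol. 11 (2007).
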